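# The approximability of multi-level Steiner trees and single-sink buy-at-bulk

Claude

*Autonomous unpublished manuscript*

**Abstract.** The multi-level Steiner tree problem with general level-dependent edge costs is also known as Priority Steiner Tree. For two decades its approximability has been known only to lie between $\Omega(\log\log n)$ and $O(\log n)$, and the same gap has stood for single-sink non-uniform buy-at-bulk. We show that the best ratio achievable for Priority Steiner Tree in quasi-polynomial time is
$$\Theta\!\left(\frac{\log n\,\log\log\log n}{(\log\log n)^2}\right),$$
unless NP has randomized subexponential-time algorithms. The lower bound also holds for single-sink buy-at-bulk with unit demands. For Priority Steiner Tree we also give the first polynomial-time $o(\log n)$-approximation, and we prove that with $\ell$ levels it is NP-hard to approximate within $\ell-\varepsilon$.

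## 1. Introduction

An instance of **Priority Steiner Tree (PST)** is an undirected multigraph on $n$ vertices with nonnegative edge costs, a root $r$, and $k$ terminals. Every edge and every terminal has a level in $\{1,\dots,\ell\}$, and level 1 is the most important. An edge is *allowed* for a terminal $t$ if its level is at most that of $t$. An edge set *serves* $t$ if it contains a $t$–$r$ path of edges allowed for $t$. The goal is a cheapest edge set serving all terminals.

PST is equivalent to the multi-level Steiner tree problem of Ahmed et al. [1] with general costs [2]. There one builds nested trees on nested terminal sets, and the price of an edge is a monotone function of the most important level that uses it. To pass to PST, make one parallel copy of each edge per level. To go back, give an edge a prohibitive price at the levels that may not use it.

In **Cost-Distance**, the standard form of single-sink non-uniform buy-at-bulk, edges have costs and unrelated lengths, and terminals have demands. The goal is an edge set $F$ minimizing
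$$\operatorname{cost}(F)+\sum_t \operatorname{demand}(t)\cdot(\text{length of a shortest } t\text{–}r \text{ path in } F).$$

### Previous results

Let $\rho\le\ln4+\varepsilon$ be the approximation ratio for Steiner tree [4].

- If the prices at different levels are proportional, there are constant-factor approximations [1, 5].
- For PST, Charikar, Naor and Schieber [5] gave a $\min\{O(\log k),\ell\rho\}$-approximation. Only the constant in front of the logarithm has since been improved [9].
- For Cost-Distance, Meyerson, Munagala and Plotkin [17] gave an $O(\log k)$-approximation, derandomized in [6].
- For both problems, the best hardness bound is $\Omega(\log\log n)$, due to Chuzhoy, Gupta, Naor and Sinha [8]. It assumes $\mathrm{NP}\not\subseteq\mathrm{DTIME}(n^{O(\log\log\log n)})$.

Stronger lower bounds are known for directed, node-weighted and multicommodity variants; see [11, 12]. Ahmed et al. [1] ask whether one can do better than combining single-level solutions, and whether multiple levels lead to stronger inapproximability. We answer both questions for general costs.

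### New results

For large $x$, put
$$\Lambda(x)=\frac{\log x\,\log\log\log x}{(\log\log x)^2}.$$

**Theorem 1.** The following hold for PST, and for Cost-Distance with unit demands.

(a) No randomized quasi-polynomial-time algorithm has ratio $o(\Lambda(n))$, unless $\mathrm{NP}\subseteq\bigcap_{\gamma>0}\mathrm{BPTIME}(2^{n^\gamma})$.

(b) For any fixed $\varepsilon>0$, no such algorithm has ratio $\log^{1-\varepsilon}n$, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{\operatorname{polylog}n})$.

**Theorem 2.** PST has

(a) a randomized quasi-polynomial-time algorithm with expected ratio $O(\Lambda(k))$;

(b) a deterministic polynomial-time algorithm with ratio $O(\Lambda(k)\log\log k)=o(\log k)$.

**Theorem 3.** For every fixed $\ell\ge2$ and $\varepsilon>0$, it is NP-hard to approximate $\ell$-level PST within $\ell-\varepsilon$.

Theorems 1(a) and 2(a) match up to a constant factor. Theorem 3 shows that, for a fixed number of levels, solving each level separately is optimal up to the factor $\rho<1.39$.

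The assumptions in Theorem 1 are stronger than that of [8], but both follow from the randomized Exponential Time Hypothesis. A factor $\log\log k$ remains open for polynomial-time PST algorithms. We do not improve the upper bound for Cost-Distance or the constants for proportional costs.

### Ideas and credit

The hard instance is a recursive series-parallel graph with terminals attached at every scale, in the spirit of [8, 16]. In a Yes instance, one path passes next to every terminal. In a No instance, the pieces of a path that lie near a given terminal behave like a critical branching process. A path bought at scale $i$ then helps only an $O(1/(j-i))$ share of the terminals at scale $j$. Critical branching processes also underlie the lower bounds for group Steiner tree [14, 15]. Here we must control purchases made at all scales at once, which we do by a change of measure.

The algorithm exploits the same harmonic profile. It applies the rounding of Garg, Konjevod and Ravi [10], analyzed as in [13, 19], to recursive decompositions like those of [7, 12], and it restarts the rounding at every scale.

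Throughout, $[a]=\{1,\dots,a\}$ and $H_a$ is the $a$-th harmonic number.

## 2. A branching process from three-dimensional matching

We use the following theorem of Petrank [18]. There are constants $B\ge2$ and $\delta_0>0$ for which this problem is NP-hard. The input is a set of triples in $X\times Y\times Y'$, where $X,Y,Y'$ are disjoint sets of size $m$ and each element lies in at most $B$ triples. One must distinguish

- **Yes:** there is a perfect matching;
- **No:** every matching has at most $(1-\delta_0)m$ triples.

We may assume that every element lies in some triple. By adding disjoint new triples, which at worst halves $\delta_0$, we may assume that $m$ is a power of two. Let $\delta=\delta_0/4$ and $d=2m$, and identify $Y\cup Y'$ with $\mathbb Z_d$.

A triple $(x,y,y')$ has two *ports*, with *labels* $y$ and $y'$. A *selection* picks, for each $x\in X$, one triple containing $x$. It therefore has $d$ ports.

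In a Yes instance, some selection uses every label exactly once. In a No instance, **every selection misses at least $\delta d$ labels**. Otherwise fewer than $\delta d=\delta_0m/2$ of its ports repeat an earlier label, and deleting their triples leaves too large a matching.

Fix $L\ge2$. For $0\le j\le L$, let $V_j$ be the set of sequences of $j$ ports. These are the *nodes* of depth $j$ in a rooted tree. The children of $v$ are the sequences $vp$, and the label of $vp$ is that of $p$. The tree has $N\le(2Bm)^{L+1}$ nodes.

Let each non-leaf node independently draw a uniform label. The root is *alive*. Any other node is alive if its parent is alive and drew its label. For $S\subseteq V_j$, define
$$\operatorname{ext}(S)=\Pr[\text{no node of } S \text{ is alive}].$$

A *$j$-clan* is a subtree with an arbitrary root and all leaves at depth $j$, in which each non-leaf has exactly the $d$ children given by some selection. The selection may vary from node to node.

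**Lemma 4.** In a No instance, take pairwise disjoint $j$-clans rooted at depths less than $j$, with $c_id^i$ of them rooted at depth $i$. Let $S$ be the set of their leaves. Then, with $C=8e^{4/\delta}/\delta$,
$$\operatorname{ext}(S)\ge\exp\Big(-C\sum_{i<j}\frac{c_i}{j-i}\Big).$$

*Proof.* The *height* of a node is $j$ minus its depth. In a clan whose root has height $t$, *mark* the nodes of heights $1,\dots,\lceil t/2\rceil$. Put $\varepsilon_s=2/(s+1)$.

Let $P$ be the law of the uniform draws. Define another law $Q$ from the top down. With probability $\varepsilon_s$, an alive marked node of height $s$ draws uniformly from the labels that its selection misses. In all other cases a node draws uniformly from $\mathbb Z_d$.

The parent of each node of $S$ is marked, and $\varepsilon_1=1$. So under $Q$ no node of $S$ is ever alive. The data-processing inequality for relative entropy gives
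$$-\ln\operatorname{ext}(S)\le \mathrm{KL}(Q\|P).$$
At an alive marked node of height $s$, the draw has $\chi^2$-divergence at most $\varepsilon_s^2/\delta$ from uniform. Since $\mathrm{KL}\le\chi^2$, the chain rule gives
$$\mathrm{KL}(Q\|P)\le\frac1\delta\sum_{v\text{ marked}}Q(v\text{ alive})\,\varepsilon_{\operatorname{height}(v)}^2. \tag{1}$$

The probability $Q(v\text{ alive})$ is a product with one factor for each step from the root down to $v$.

- A step from an unmarked node contributes $1/d$.
- A step from a marked node of height $s$ to a child in the same clan contributes $(1-\varepsilon_s)/d$.
- Any other step from a marked node of height $s$ is an *exit*. It contributes at most $(1+\varepsilon_s/\delta)/d$.

After an exit at height $s$, any further clan on the path has its root at height at most $s-1$, because the clans are disjoint subtrees. The next exit therefore has height at most $\lceil(s-1)/2\rceil\le s/2$. It follows that $\sum\varepsilon_s\le4$ over all exits on the path, and so the product of their factors $1+\varepsilon_s/\delta$ is at most $e^{4/\delta}$.

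Now take a clan rooted at depth $i$. Put $t=j-i$ and $\tau=\lceil t/2\rceil$. For $1\le s\le\tau$ the clan has $d^{t-s}$ nodes of height $s$, and each satisfies
$$Q(v\text{ alive})\le e^{4/\delta}d^{-(j-s)}\prod_{a=s+1}^{\tau}\frac{a-1}{a+1}
=e^{4/\delta}d^{-(j-s)}\frac{s(s+1)}{\tau(\tau+1)}.$$
The contribution of this clan to (1) is thus at most
$$\frac{e^{4/\delta}}{\delta d^{i}}\sum_{s=1}^{\tau}\frac{s(s+1)}{\tau(\tau+1)}\cdot\frac4{(s+1)^2}
\le\frac{4e^{4/\delta}}{\delta d^i(\tau+1)}\le\frac{C}{d^i(j-i)}.$$
Summing over the clans proves the lemma. ∎

We next replace the random draws by a small sample. A *shift* $\sigma$ assigns an element of $\mathbb Z_d$ to each non-leaf node. It defines a *coloring* $\chi$, which gives each node of depth $j$ a word in $\mathbb Z_d^j$. The root gets the empty word, and
$$\chi(vp)=\big(\chi(v),\ \operatorname{label}(p)+\sigma(v)\big).$$
Given colorings $\chi_1,\dots,\chi_R$ and a set $S\subseteq V_j$, let $\operatorname{miss}(S)$ be the fraction of pairs $(z,w)\in[R]\times\mathbb Z_d^j$ with $w\notin\chi_z(S)$.

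**Lemma 5.** There are $R$ colorings such that, for all $j\le L$ and all $S\subseteq V_j$,
$$\operatorname{miss}(S)\ge\operatorname{ext}(S)-\frac{1+|S|/d^j}{L}. \tag{2}$$
More precisely:

(a) $R=\operatorname{poly}(m,L)$ independent uniform shifts satisfy (2) with probability at least $9/10$.

(b) For fixed $L$, colorings satisfying (2) can be constructed in deterministic polynomial time.

*Proof.* (a) Put $\eta=L^{-2}$ and $R=\lceil d\eta^{-3}\ln(N+1)\rceil$. For $x\in[0,1]^{V_i}$, define
$$\|x\|=d^{-i}\sum_vx_v,\qquad \Psi_i(x)=\frac1{Rd^i}\sum_{z,w}\ \prod_{v:\,\chi_z(v)=w}(1-x_v).$$
For $x\in[0,1]^{V_{i+1}}$, define $x^\uparrow\in[0,1]^{V_i}$ by
$$1-x^\uparrow_v=\frac1d\sum_{u\in\mathbb Z_d}\ \prod_{p:\,\operatorname{label}(p)=u}(1-x_{vp}).$$
Then $x_v^\uparrow\le\frac1d\sum_px_{vp}$, so $\|x^\uparrow\|\le\|x\|$. We claim that with probability at least $9/10$,
$$\Psi_i(x^\uparrow)-\Psi_{i+1}(x)\le\eta(1+\|x\|)\qquad\text{for all } i<L \text{ and all } x\in[0,1]^{V_{i+1}}. \tag{3}$$

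Fix $i$ and $x$, and condition on the shift values at depths less than $i$. These determine the colors at depth $i$. Group the terms of $\Psi_{i+1}(x)$ by $z$ and by the first $i$ letters of the color. This writes $\Psi_{i+1}(x)$ as an average of $Rd^i$ variables in $[0,1]$. They depend on disjoint sets of shift values, so they are independent. Their average has mean $\Psi_i(x^\uparrow)$. By Hoeffding's inequality, the left side of (3) exceeds $\eta$ with probability at most
$$\exp(-2\eta^2Rd^i)\le(N+1)^{-2d^{i+1}/\eta}.$$

There are at most $(N+1)^{d^{i+1}/\eta}$ zero-one vectors with $\|x\|\le1/\eta$, and (3) is trivial for the other zero-one vectors. By a union bound, (3) holds for all $i$ and all zero-one vectors with probability at least $9/10$. Both sides of (3) are multilinear in $x$, so the inequality extends from the vertices of the cube to the whole cube. This proves the claim.

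Start from the indicator vector $\mathbf 1_S$, for which $\Psi_j(\mathbf 1_S)=\operatorname{miss}(S)$, and apply $\uparrow$ repeatedly. The entry obtained at a node $v$ is the probability that some node of $S$ at or below $v$ is alive, given that $v$ is alive. After $j$ steps the value of $\Psi_0$ is therefore $\operatorname{ext}(S)$. Adding the $j$ instances of (3) gives (2).

(b) Fix $w\in\mathbb Z_d^j$. Under a uniform shift, the set of nodes of color $w$ has the same law as the set of alive nodes of depth $j$. A node has at most $B$ children with any one label. So this set is determined by adaptively reading at most $1+B+\dots+B^{L-1}\le B^L$ shift values. Any $B^L$-wise independent uniform family of shifts thus gives $\operatorname{miss}=\operatorname{ext}$.

To build such a family, assign the nodes distinct points of a field of size $2^a\in[N,2N)$. Take all polynomials of degree less than $B^L$, composed with a fixed balanced map to $\mathbb Z_d$. There are at most $(2N)^{B^L}$ of them. ∎

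## 3. The hardness results

### 3.1 The instance

Fix colorings satisfying (2) and an integer $g\ge2$. Put $\Gamma=[R]\times[g]$ and $D=d|\Gamma|$.

We recursively define *segments* and *links*, each of which is a graph with two *poles*. There is a segment $\langle v,\theta\rangle$ of depth $j$ for each $v\in V_j$ and $\theta\in\Gamma^j$. We call $\theta$ its *type*.

- A segment of depth $L$ is a single edge of cost 1 and level 1.
- For $j\ge1$, $v\in V_j$, $\theta\in\Gamma^{j-1}$ and $z\in[R]$, the *link* $\langle v,\theta,z\rangle$ of depth $j$ is the series composition of the segments $\langle v,\theta(z,b)\rangle$ for $b=1,\dots,g$. We call $b$ the *position* of the segment. The vertex between positions $b$ and $b+1$ is *joint* $b$ of the link.
- A segment $\langle v,\theta\rangle$ of depth less than $L$ is built in three steps. For each triple, form a chain by putting in series the $2R$ links $\langle vp,\theta,z\rangle$, where $p$ is a port of the triple and $z\in[R]$. For each $x\in X$, put in parallel the chains of the triples containing $x$. Finally, put these $m$ graphs in series.

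Thus a simple pole-to-pole path in a segment $\langle v,\theta\rangle$ of depth less than $L$ determines a selection. The path runs through exactly the $D$ segments $\langle vp,\theta\alpha\rangle$ with $p$ in that selection and $\alpha\in\Gamma$.

The base graph is the segment of depth 0, and the root $r$ is one of its poles.

For $1\le j\le L$, a *bundle* of depth $j$ is indexed by $(\theta,z,w)\in\Gamma^{j-1}\times[R]\times\mathbb Z_d^j$. It consists of all links $\langle v,\theta,z\rangle$ with $\chi_z(v)=w$. There are $D^j/g$ such bundles. They are nonempty and partition the links of depth $j$.

For each bundle of depth $j$ and each $b\in[g-1]$, add a terminal of level $j$. Join it to joint $b$ of every link in the bundle by an *attachment*, an edge of cost 0 and level $j$.

The instance has size $(mRg)^{O(L)}$. Each joint has exactly one attachment. A non-pole vertex of a depth-$j$ segment is incident only to edges of that segment and to attachments of level greater than $j$.

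**Lemma 6.** In a Yes instance, for any choice of shifts, the base graph has a path from $r$ of cost $D^L$ to which every terminal has an attachment. In particular $\mathrm{OPT}\le D^L$.

*Proof.* Use the selection given by a perfect matching in every segment. The resulting path has $D^L$ edges. It runs through every link whose node consists of ports of the matching. These ports carry every label once, so by induction the $d^j$ such nodes of depth $j$ receive all $d^j$ colors in each coloring. The path therefore runs through a link of every bundle. ∎

### 3.2 Soundness

Let $F$ be any edge set. A segment is *crossed* if $F$ contains a path between its poles that uses only edges of that segment.

**Lemma 7.** If $F$ serves all terminals of a bundle of depth $j$, then the links of that bundle contain at least $g-1$ crossed segments of depth $j$.

*Proof.* Otherwise there are positions $b_1<b_2$ at which no link of the bundle has a crossed segment. Let $W$ consist of the terminals and joints of the bundle with indices $b_1\le b<b_2$. Take a simple allowed path in $F$ from terminal $b_1$ to $r$, and consider its last vertex in $W$.

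This vertex is a joint, because all neighbors of a terminal in $W$ lie in $W$. Its attachment leads into $W$, so the path next enters one of the two adjacent segments. Attachments of level greater than $j$ are not allowed. The path must therefore continue inside that segment to its other pole, and the segment is crossed. Its position then lies strictly between $b_1$ and $b_2$, so its other pole is in $W$. This is a contradiction. ∎

In each crossed segment of depth less than $L$, fix a simple crossing path. The $D$ segments of the next depth on this path are its *heirs*, and they are crossed. A crossed segment that is not an heir is a *founder*. Every crossed segment descends through heirs from a unique founder, possibly itself.

Let $c_iD^i$ be the number of founders of depth $i$. They have $c_iD^j$ descendants at depth $j\ge i$. Counting at depth $L$ gives
$$\operatorname{cost}(F)=\mu D^L,\qquad\text{where }\mu=c_0+\dots+c_L.$$
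Let $\beta_j$ be the fraction of depth-$j$ bundles that have a terminal not served by $F$.

**Lemma 8.** In a No instance, for all $0\le h\le j<L$,
$$c_h+\dots+c_{j+1}\ \ge\ \Big(1-\frac1g\Big)\left[\exp\Big(-C\sum_{i<h}\frac{c_i}{j-i}\Big)-\frac{1+\mu}L-\beta_{j+1}\right].$$

*Proof.* Call a crossed segment *old* if its founder has depth less than $h$.

Fix $\theta\in\Gamma^j$ and consider the old segments whose types are prefixes of $\theta$. Each is determined by its node. These nodes form disjoint $j$-clans, one for each founder among the segments. Let $c_i(\theta)d^i$ be the number of these clans rooted at depth $i$, and let $S_\theta\subseteq V_j$ be the set of their leaves.

For $i<h$, the average of $c_i(\theta)$ over $\theta$ is $c_i$. Also $|S_\theta|/d^j=\sum_{i<h}c_i(\theta)$. Lemma 4, inequality (2) and Jensen's inequality give
$$a:=\mathbb E_\theta\operatorname{miss}(S_\theta)\ge\exp\Big(-C\sum_{i<h}\frac{c_i}{j-i}\Big)-\frac{1+\mu}L.$$

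By definition, $a$ is the fraction of bundles $(\theta,z,w)$ of depth $j+1$ for which the length-$j$ prefix of $w$ is not in $\chi_z(S_\theta)$. Such a bundle contains no old segment of depth $j+1$. Indeed, that segment would be an heir of an old segment $\langle v,\theta\rangle$, and $\chi_z(v)$ would be this prefix.

By Lemma 7, at least $(g-1)(a-\beta_{j+1})D^{j+1}/g$ crossed segments of depth $j+1$ are therefore not old. The number of such segments is exactly $(c_h+\dots+c_{j+1})D^{j+1}$. ∎

### 3.3 Proof of Theorem 1

Take $g=2$ and the colorings of Lemma 5(a). Consider a No instance for which (2) holds. For any $F$, put $K=\mu+\sum_j\beta_j$. Sum Lemma 8 with $h=j$ over $j=0,\dots,L-1$, and apply Jensen's inequality:
$$5K+1\ \ge\ \sum_{j=0}^{L-1}\exp\Big(-C\sum_{i<j}\frac{c_i}{j-i}\Big)\ \ge\ L\exp\Big(-\frac{CKH_L}{L}\Big).$$
Let
$$\kappa(L)=\frac{L\ln\ln L}{2CH_L}.$$
If $K\le\kappa(L)$, the right side is at least $L/\sqrt{\ln L}$, while the left side is $O(L\ln\ln L/\ln L)$. Hence, for all sufficiently large $L$,
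$$\mu+\sum_j\beta_j>\kappa(L)\qquad\text{for every } F. \tag{4}$$

**PST.** A feasible $F$ has all $\beta_j=0$. So the optimum is at most $D^L$ in a Yes instance and more than $\kappa(L)D^L$ in a No instance.

**Cost-Distance.** As in [8], we simulate levels by geometrically growing lengths. Keep the graph and its costs. Base edges get length 0. A level-$j$ attachment gets length $(2L)^{j-L}/L$. Each of the $D^j/2$ level-$j$ terminals gets demand $(2LD)^{L-j}$.

In the solution of Lemma 6, a level-$j$ terminal pays $D^{L-j}/L$ for distance. The objective is thus at most $\frac32D^L$.

In any solution $F$, a level-$j$ terminal that is not served must use an attachment of level greater than $j$. It then pays at least $2D^{L-j}$. The objective is thus at least $(\mu+\sum_j\beta_j)D^L$, which by (4) exceeds $\kappa(L)D^L$ in a No instance.

To obtain unit demands, replace a demand of $q$ by $q$ pendant terminals on edges of zero cost and length.

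**Parameters.** For both problems we have a randomized reduction with gap $\Omega(\kappa(L))$. Its running time and output size are $(mL)^{O(L)}$, and $n\ge2^L$.

For (a), suppose an algorithm with ratio $o(\Lambda(n))$ runs in time $2^{(\log n)^a}$, with $a\ge1$. Given $\gamma>0$, take $L=\lceil m^{\gamma/(2a)}\rceil$. Then $L\le\log_2n=O(L\log L)$, so $\Lambda(n)=O(\kappa(L))$. The algorithm therefore distinguishes Yes from No instances, with bounded error, in time $O(2^{m^\gamma})$. The matching problem is NP-hard and $\gamma$ is arbitrary, so (a) follows.

For (b), take $L=\lceil(\log m)^{2/\varepsilon}\rceil$, assuming $\varepsilon<1$. Then $n$ is quasi-polynomial in $m$ and $\log n=O(L^{1+\varepsilon/2})$. Hence $\log^{1-\varepsilon}n=O(L^{1-\varepsilon/2})=o(\kappa(L))$. ∎

### 3.4 Proof of Theorem 3

Let $g$ and $J$ be large constants and put $L=\ell J$. Use Lemma 5(b), so that the reduction is deterministic and polynomial. Keep only the terminals and attachments of levels $J,2J,\dots,\ell J$, and renumber these levels $1,\dots,\ell$. A Yes instance still has optimum at most $D^L$.

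Let $F$ be feasible in a No instance, and suppose $\mu\le\ell$. Viewed in the original graph, $F$ has $\beta_{aJ}=0$ for each $a\in[\ell]$. Apply Lemma 8 with $h=(a-1)J+1$ and $j=aJ-1$. Every $i<h$ has $j-i\ge J-1$, so
$$c_{(a-1)J+1}+\dots+c_{aJ}\ge\Big(1-\frac1g\Big)\Big[e^{-C\ell/(J-1)}-\frac{1+\ell}{\ell J}\Big]>1-\frac\varepsilon\ell$$
when $g$ and $J$ are large enough. Summing over $a$ gives $\mu>\ell-\varepsilon$. ∎

## 4. The algorithms

Order the terminals by nondecreasing level, with $r$ placed first, and write $s<t$ for this order. Let $\operatorname{dist}_t$ be the cheapest-path distance using edges allowed for $t$, where $r$ is given level 1.

An edge set *covers* $t$ if it joins $t$ to some $s<t$ by edges allowed for $t$. By induction on the order, an edge set that covers every terminal is feasible.

### 4.1 Penalties and caterpillars

Fix an optimal solution. Start from the tree $P_r=\{r\}$ and process the terminals in order. For terminal $t$, follow an allowed simple $t$–$r$ path of the solution until it first meets the current tree, and add this initial part $P_t$.

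The paths $P_t$ are edge-disjoint and have total cost at most OPT. Each $P_t$ ends at a vertex $v_t$ of some $P_s$ with $s<t$. Fix one such $s$ as the *parent* of $t$. Every edge present just after $P_t$ is added is allowed for $t$.

A terminal can be covered on its own by paying its *penalty*
$$\pi_t=\min_{s<t}\operatorname{dist}_t(t,s).$$
Rank the terminals $1,\dots,k$ by nonincreasing penalty, and give $t$ the *weight* $w_t=1/\operatorname{rank}(t)$. As in [5, 9],
$$\pi_t\le2\,\mathrm{OPT}\cdot w_t. \tag{5}$$
To see this, list the root and the terminals of rank at most $x$ along a depth-first tour of the tree. Some consecutive pair is joined by a tree path of cost at most $2\,\mathrm{OPT}/x$. This path is allowed for the member of the pair that is later in the order $<$. So the $x$-th largest penalty is at most $2\,\mathrm{OPT}/x$.

Paying all penalties gives ratio $2H_k$, so we may assume that $k$ is large.

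A *caterpillar* consists of a *leader* $s$, which is a terminal or the root, and a sequence of *stops* $(u_1,t_1),\dots,(u_a,t_a)$. Each $u_i$ is a vertex, and each $t_i>s$ is a terminal, called a *client*. With $u_0=s$, the cost of the caterpillar is
$$\sum_{i=1}^a\big(\operatorname{dist}_s(u_{i-1},u_i)+\operatorname{dist}_{t_i}(u_i,t_i)\big).$$
Buying the corresponding paths covers all its clients. Its weight is the total weight of its clients.

Fix an integer $q\ge2$ and put $h=\lfloor\log_qk\rfloor$. For $0\le i\le h$, define the *block*
$$T_i=\{t:q^i\le\operatorname{rank}(t)<q^{i+1}\}.$$
Each block has weight $w(T_i)\le1+\ln q\le q$.

**Lemma 9.** Let $A\subseteq T_j\cup\dots\cup T_h$ with $w(A)\le q$. There are caterpillars of total cost at most $5\,\mathrm{OPT}$, each of weight at most $q^{2-j}$, whose clients are exactly the members of $A$, each occurring once.

*Proof.* For each $s$, list the terminals $t\in A$ with parent $s$ by the position of $v_t$ along $P_s$, starting from $s$. Cut this list into consecutive chunks, closing a chunk as soon as its weight reaches $q^{1-j}$. Each chunk has weight at most $q^{1-j}+q^{-j}\le q^{2-j}$.

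The first chunk becomes a caterpillar with leader $s$ and stops $(v_t,t)$.

In each later chunk, make its $<$-least terminal $t^*$ the leader, with stops $(v_t,t)$ for its other terminals, if any. Since $P_s$ is allowed for $t^*$, this caterpillar costs at most the paths $P_t$ of the chunk plus twice the portion of $P_s$ that the chunk spans. The portions used by different chunks are edge-disjoint. So the caterpillars built so far cost at most $3\,\mathrm{OPT}$ in total.

Finally, cover each $t^*$ by a one-stop caterpillar of cost $\pi_{t^*}\le2\,\mathrm{OPT}\,q^{-j}$. Each later chunk follows a chunk of weight at least $q^{1-j}$, so there are at most $w(A)/q^{1-j}\le q^j$ of them. This adds at most $2\,\mathrm{OPT}$. ∎

### 4.2 Proof of Theorem 2(a)

Take $q=\lceil1+\ln k\rceil$, so that the total weight $H_k$ is at most $q$.

**Lemma 10.** Given $0\le j\le h$ and $p\in(0,1]$, one can sample in quasi-polynomial time an edge set of expected cost at most $5p\,\mathrm{OPT}$ such that each $t\in T_i$ with $i\ge j$ is uncovered with probability at most $\exp(-p/(i-j+3))$.

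*Proof.* Let $A=T_j\cup\dots\cup T_h$. For $t\in T_i\subseteq A$, put $y_t=i-j+3$.

*A forest of decompositions.* We build a forest whose nodes alternate between *tasks* and *plans*. A task $(s,u,u')$ stands for traveling from vertex $u$ to vertex $u'$ with leader $s$. Each task belongs to a *round*. The roots are $k$ copies of every task $(s,s,u')$, and they are in round 1.

The children of a task $(s,u,u')$ in round $y$ are the following plans.

- The empty plan has cost $\operatorname{dist}_s(u,u')$ and no children.
- There is a plan for each sequence of stops $(u_1,t_1),\dots,(u_a,t_a)$ with $1\le a\le q$, where the $t_b\in A$ are distinct, $t_b>s$, and $y\le y_{t_b}$. Its cost is $\sum_b\operatorname{dist}_{t_b}(u_b,t_b)$. Its children are the tasks $(s,u,u_1),(s,u_1,u_2),\dots,(s,u_a,u')$, in round $y+1$.

Plans of infinite cost are omitted. After round $h+3$ only empty plans remain, so the forest has size $(nk)^{O(qh)}$, which is quasi-polynomial.

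An *execution* starts at a root, picks one of its plans, and recurses on all children of that plan. Read from left to right, its stops form a caterpillar whose cost is at most the total cost of the plans picked.

*The linear program.* Give every node a variable in $[0,1]$. Minimize $\sum_Px_P\operatorname{cost}(P)$, summed over plans $P$, subject to
$$\begin{aligned}
x_\nu&=\sum_{P\text{ child of }\nu}x_P&&\text{for each task }\nu,\\
x_\nu&=x_P&&\text{for each child }\nu\text{ of a plan }P,\\
\sum_{P\ni t}x_P&=1&&\text{for each }t\in A,\\
\sum_{P'\ni t,\ P'\text{ at or below }P}x_{P'}&\le x_P&&\text{for each plan }P\text{ and }t\in A.
\end{aligned}$$
Here $P\ni t$ means that $t$ is a client in one of the stops of $P$.

*Its value is at most $5\,\mathrm{OPT}$.* We encode each caterpillar of Lemma 9 as an execution from its own root $(s,s,u')$, where $u'$ is the vertex of its last stop. A task in round $y$ will be responsible for a stretch of consecutive stops of weight at most $q^{3-j-y}$. This holds in round 1.

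If the stretch is empty, use the empty plan. Otherwise scan the stretch. Whenever the accumulated weight exceeds $q^{2-j-y}$, put the current stop in the plan and reset the accumulated weight to zero. This selects fewer than $q$ stops. If it selects none, select any one stop. The remaining stretches each have weight at most $q^{2-j-y}$, and they pass to the child tasks.

A client $t\in T_i$ can be present in round $y$ only if $q^{-i-1}<w_t\le q^{3-j-y}$. This forces $y\le y_t$, so all the plans used exist in the forest. Each member of $A$ occurs exactly once. The indicator vector of these executions is therefore feasible, and it costs at most $5\,\mathrm{OPT}$.

*Rounding.* Solve the program. Independently for each root $\nu$, start an execution with probability $px_\nu$. At each task $\nu$ reached, independently pick its child $P$ with probability $x_P/x_\nu$. Buy the resulting caterpillars. Each plan $P$ is picked with probability $px_P$, so the expected cost is at most $5p\,\mathrm{OPT}$.

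Fix $t\in A$ and one tree of the forest. Let $Z$ count the picked plans in this tree that contain $t$. Condition on a particular plan $P\ni t$ being picked. Let $P_1,\dots,P_y=P$ be the plans on the path from the root to $P$, so $y\le y_t$.

Any plan $P'$ of this tree that can still be picked lies at or below some $P_a$. For the last such $a$, its conditional probability is at most $x_{P'}/x_{P_a}$. The last family of constraints now gives $\mathbb E[Z\mid P]\le y_t$. By Jensen's inequality, summing over the plans of this tree,
$$\Pr[Z>0]=\sum_{P\ni t}px_P\,\mathbb E[1/Z\mid P]\ge\frac p{y_t}\sum_{P\ni t}x_P.$$
The trees are independent, and $\sum_{P\ni t}x_P=1$ over the whole forest. So $t$ is uncovered with probability at most $e^{-p/y_t}$. ∎

The algorithm applies Lemma 10 independently for $j=0,\dots,h$, with
$$p=\frac{2\ln\ln h}{\ln h}\le\frac12.$$
It then pays the penalty of every terminal still uncovered. A terminal of $T_i$ remains uncovered with probability at most
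$$\exp\Big(-p\sum_{j=0}^i\frac1{i-j+3}\Big)\le\Big(\frac{i+4}3\Big)^{-p}.$$
By (5), the expected cost divided by OPT is at most
$$5p(h+1)+2(1+\ln q)\sum_{i=0}^h\Big(\frac{i+4}3\Big)^{-p}=O\big(ph+h^{1-p}\ln q\big).$$
We have $h=\Theta(\log k/\log\log k)$, $\ln q=\Theta(\ln h)$ and $h^{-p}=(\ln h)^{-2}$. The ratio is therefore $O(h\ln\ln h/\ln h)=O(\Lambda(k))$. ∎

### 4.3 Proof of Theorem 2(b)

Take $q=\lceil(\ln k)^{1/3}\rceil$. We treat each block $T_j$ separately, by a rule in the style of Zelikovsky's relative greedy algorithm [20].

Let $A$ be the uncovered part of $T_j$. While $w(A)>1$, buy a caterpillar with the least ratio of cost to weight, among those having between 1 and $q^3$ stops and distinct clients, all in $A$. Once $w(A)\le1$, pay the remaining penalties. By (5) they total at most $2\,\mathrm{OPT}$.

Every terminal of $T_j$ has weight more than $q^{-j-1}$. So the caterpillars that Lemma 9 gives for $A$ have at most $q^3$ clients each, and the least ratio is at most $5\,\mathrm{OPT}/w(A)$. A step that lowers the uncovered weight from $W$ to $W'$ thus costs at most
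$$5\,\mathrm{OPT}\,(1-W'/W)\le5\,\mathrm{OPT}\min\{1,\ln(W/W')\}.$$
Use the bound 1 for the last step and the logarithm for the others. The block then costs at most $(7+5\ln(1+\ln q))\,\mathrm{OPT}$. There are $O(\log k/\log\log k)$ blocks, so the ratio is $O(\log k\,\log\log\log k/\log\log k)$, as claimed.

It remains to find the best caterpillar in polynomial time. By color-coding [3], one can construct, in time $2^{O(q^3)}\operatorname{poly}(k)=\operatorname{poly}(k)$, a family of maps from the terminals to $[q^3]$ such that every set of at most $q^3$ terminals is mapped injectively by some member.

Fix a map and a number $\lambda$. A dynamic program minimizes $\text{cost}-\lambda\cdot\text{weight}$ over nonempty caterpillars whose clients have distinct images. Its state is the leader, the vertex of the last stop, and the set of images used, so there are polynomially many states. Trying all maps and using binary search on $\lambda$ finds the least ratio. ∎

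## References

1. R. Ahmed, P. Angelini, F. Darabi Sahneh, A. Efrat, D. Glickenstein, M. Gronemann, N. Heinsohn, S. Kobourov, R. Spence, J. Watkins, A. Wolff. Multi-level Steiner trees. arXiv:1804.02627.
2. R. Ahmed, F. Darabi Sahneh, K. Hamm, S. Kobourov, R. Spence. Kruskal-based approximation algorithm for the multi-level Steiner tree problem. arXiv:2002.06421.
3. N. Alon, R. Yuster, U. Zwick. Color-coding. *J. ACM*, 1995.
4. J. Byrka, F. Grandoni, T. Rothvoß, L. Sanità. Steiner tree approximation via iterative randomized rounding. *J. ACM*, 2013.
5. M. Charikar, J. Naor, B. Schieber. Resource optimization in QoS multicast routing of real-time multimedia. *IEEE/ACM Trans. Networking*, 2004.
6. C. Chekuri, S. Khanna, J. Naor. A deterministic algorithm for the cost-distance problem. *SODA*, 2001.
7. C. Chekuri, M. Pál. A recursive greedy algorithm for walks in directed graphs. *FOCS*, 2005.
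8. J. Chuzhoy, A. Gupta, J. Naor, A. Sinha. On the approximability of some network design problems. *SODA*, 2005; *ACM Trans. Algorithms*, 2008.
9. F. Darabi Sahneh, S. Kobourov, R. Spence. Approximation algorithms for priority Steiner tree problems. arXiv:2108.13544.
10. N. Garg, G. Konjevod, R. Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. *J. Algorithms*, 2000.
11. I. Gholami, M. Hajiaghayi. Nonuniform buy-at-bulk network design: improved approximation and LP integrality gap. arXiv:2611.06894.
12. R. Ghuge, V. Nagarajan. Quasi-polynomial algorithms for submodular tree orienteering and other directed network design problems. arXiv:1812.01768.
13. F. Grandoni, B. Laekhanukit, S. Li. $O(\log^2k/\log\log k)$-approximation algorithm for directed Steiner tree: a tight quasi-polynomial-time algorithm. *STOC*, 2019.
14. E. Halperin, G. Kortsarz, R. Krauthgamer, A. Srinivasan, N. Wang. Integrality ratio for group Steiner trees and directed Steiner trees. *SIAM J. Comput.*, 2007.
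15. E. Halperin, R. Krauthgamer. Polylogarithmic inapproximability. *STOC*, 2003.
16. M. Imase, B. Waxman. Dynamic Steiner tree problem. *SIAM J. Discrete Math.*, 1991.
17. A. Meyerson, K. Munagala, S. Plotkin. Cost-distance: two metric network design. *SIAM J. Comput.*, 2008.
18. E. Petrank. The hardness of approximation: gap location. *Computational Complexity*, 1994.
19. T. Rothvoß. Directed Steiner tree and the Lasserre hierarchy. arXiv:1111.5473.
20. A. Zelikovsky. Better approximation bounds for the network and Euclidean Steiner tree problems. Technical report, University of Virginia, 1996.
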